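\documentclass[12pt]{article}
\usepackage{amssymb,amsmath,amsthm,enumitem}
\usepackage[margin=1in]{geometry}
\def\R{\mathbb{R}}
\def\Z{\mathbb{Z}}
\def\C{\mathbb{C}}
\def\T{\mathbb{T}}
\def\bP{\mathbb{P}}
\def\cF{\mathcal{F}}
\def\cH{\mathcal{H}}
\def\cR{\mathcal{R}}
\def\Leb{{\rm Leb}}
\def\ri{{\rm i}}
\def\re{{\rm e}}
\def\Re{\operatorname{Re}}
\def\Im{\operatorname{Im}}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}{Definition}

\begin{document}

\title{Synchronization under Arbitrary Forcing in Piecewise-Smooth, Continuous Maps.}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Resonance in piecewise-smooth, continuous maps is modeled by circle homeomorphisms with corners.
We prove that a corner, however weak, produces exponential contraction under every forcing sequence.
For each $\varepsilon>0$ there is a rate $\lambda>0$, independent of the forcing and of the initial point,
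such that for large $n$ the derivative after $n$ steps is at most $\re^{-\lambda n}$
for all frequencies outside a set of measure $\varepsilon$.
No randomness, stationarity or Diophantine condition is assumed.
The result also holds for critical circle maps, and it extends to sufficiently dissipative maps in $N$ dimensions.
For circle maps with ergodic forcing we deduce that, at almost every frequency,
almost every orbit converges to an attracting invariant graph.
In particular, a corner reduces the set of frequencies that give multi-frequency quasiperiodicity to measure zero.
\end{abstract}

\section{Introduction}
\label{sec:INTRO}

Oscillators that contain a switch are often described by maps that are continuous
but have a discontinuous derivative on {\em switching manifolds}.
The resonance tongues of such maps differ from those of smooth systems.
For piecewise-linear maps they pinch at {\em shrinking points}.
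Simpson and Meiss unfolded these points in any dimension \cite{SiMe09}
and determined how nonlinear terms open them \cite{SiMe10}.
Those results concern one tongue at a time.
A global question lies behind them:
for how many frequencies does a nonsmooth oscillator lock to the signal that drives it?

The basic example is the forced sawtooth map
\begin{equation}
x_{j+1} = x_j + k \, {\rm dist}(x_j,\Z) + t + \xi_j \;, \qquad 0<k<1 \;,
\label{eq:saw}
\end{equation}
where $x_j$ is a phase, $t$ is the natural frequency and $\xi_0,\xi_1,\ldots$ is an input signal.
Shrinking points were discovered in the unforced sawtooth map \cite{YaHa87},
and its skew versions approximate the dynamics near shrinking points in $\R^N$ \cite{Si18}.

A good deal is known in the absence of an input.
If $f$ is a smooth circle diffeomorphism then $f+t$ is smoothly conjugate to an irrational rotation
for a set of $t$ of positive measure \cite{He77}.
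In contrast, locking has full measure for critical circle maps \cite{Sw88} and for maps with one corner \cite{KhVu91}.
The piecewise-linear case was raised in \cite{CaGa96}.
For two pieces it has been settled for almost every choice of slopes \cite{Gh21}
and for reciprocal slopes \cite{KaIb26}.
These proofs use periodic orbits or renormalization, and neither tool is available for a general input.

Results for forced maps have required special inputs or strong nonlinearity.
Independent random maps typically contract \cite{An84,Ma17};
see \cite{GoKl23} for independent projective maps that are not identically distributed.
Strongly contracting, quasiperiodically forced maps have strange nonchaotic attractors
for parameter sets of positive measure \cite{Ja09}.
Numerical work on the quasiperiodically forced Arnold map indicates that
three-frequency quasiperiodicity gives way to such attractors as the nonlinearity grows \cite{DiGr89}.

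We show that for a map with a corner no assumption on the input is needed.
For (\ref{eq:saw}) the statement is as follows.
Given $k$ and $\varepsilon>0$, there exist $\lambda>0$ and $n_0$ such that
for {\em every} sequence $(\xi_j)$, every $x_0 \notin \frac12 \Z$ and every $n \ge n_0$,
\begin{equation}
\Leb \left\{ t \in [0,1] ~\Big|~ \frac{\partial x_n}{\partial x_0} > \re^{-\lambda n} \right\} < \varepsilon \;.
\label{eq:main}
\end{equation}
An input can be tuned to defeat contraction at chosen frequencies,
but no input defeats it at a proportion $\varepsilon$ of them.
The general result, Thm.~\ref{th:main} in \S\ref{sec:SYNC},
allows any number of corners, critical points,
a different map at each step, and small perturbations.
From it we obtain an almost-everywhere synchronization theorem for ergodic forcing (Thm.~\ref{th:erg})
and a version of (\ref{eq:main}) in $N$ dimensions (Thm.~\ref{th:N}).

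The proof has two parts.
First, by counting crossings between orbits of different frequencies,
we show that a failure of (\ref{eq:main}) would produce a stationary system
with square-integrable invariant densities on a set of frequencies of positive measure.
Second, we show that the maps of such a system cannot have corners.
For this we make $t$ complex and glue strips together, which turns the circle into a plane curve.
The densities force this curve to be nearly straight at all scales,
whereas a corner makes it spiral by an amount that does not depend on $t$.

Several ideas are borrowed.
The gluing is Arnold's construction of the complex rotation number, see \cite{BuGo15},
applied to a sequence of maps.
The strategy is modeled on Kotani's theory of Schr\"odinger operators \cite{Ko84},
its extension to monotonic ${\rm SL}(2,\R)$ cocycles \cite{AvKr15},
and Remling's use of reflectionless limits \cite{Re11}.
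The crossing count resembles the $L^2$ transversality method of \cite{PeSo96}
and is related to the formula for increments of the rotation number in \cite{DuGo25}.

Section \ref{sec:MAPS} defines the maps that we study and \S\ref{sec:CROSS} gives the crossing count.
The strips are glued in \S\ref{sec:WELD}, and a measure of straightness is constructed in \S\ref{sec:MOD}.
The theorems are stated in \S\ref{sec:SYNC} and proved in Appendix \ref{sec:PROOFS}.
We write $\T = \R/\Z$, and $|A|$ or $\Leb(A)$ for Lebesgue measure.

\section{Forced circle maps}
\label{sec:MAPS}

Let $\cH$ be the set of increasing homeomorphisms $f$ of $\R$ with $f(x+1) = f(x)+1$,
equipped with the uniform metric.
For $f \in \cH$, $x \in \R$ and $\tau>0$ let
\[
Q_f(x,\tau) = \frac{f(x+\tau)-f(x)}{f(x)-f(x-\tau)} \;.
\]
The map $f$ is {\em $L$-quasisymmetric} if $1/L \le Q_f \le L$.
It is {\em symmetric} if $Q_f(x,\tau) \to 1$ as $\tau \to 0$, uniformly in $x$ \cite{GaSu92}.
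Every $C^1$ diffeomorphism is symmetric.

\begin{definition}[Rough Family]
A compact set $\cF \subset \cH$ is {\em rough} if, for some $L \ge 1$,
all of its members are $L$-Lipschitz and $L$-quasisymmetric, and none of them is symmetric.

It is in addition {\em piecewise-smooth} if $\cF = \{ f_\xi \}$,
where $f_\xi$ depends continuously on a point $\xi$ of a compact metric space $\Xi$,
and if there are finitely many continuous functions $c_i : \Xi \to \T$, the {\em switching points},
such that $f_\xi'(x)$ exists and is jointly continuous wherever $x$ differs from every $c_i(\xi)$.
\end{definition}

At a corner $c$ the ratio $Q_f(c,\tau)$ tends to $f'(c^+)/f'(c^-) \ne 1$.
Hence a compact set of uniformly bi-Lipschitz maps, each with at least one corner, is rough.
This covers (\ref{eq:saw}) for inputs of any size, because $\xi_j$ may be reduced modulo $1$.
It also covers the action on rays of a planar piecewise-linear map at a border-collision bifurcation,
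when the two matrices have positive, unequal determinants.
There the ratio of the one-sided slopes is the ratio of the determinants.
Finally, the critical Arnold maps
\begin{equation}
f_\xi(x) = x - \frac{K}{2\pi} \sin (2 \pi x) + \xi \;, \qquad K = 1 \;, \quad \xi \in [0,1] \;,
\label{eq:arnold}
\end{equation}
form a rough family, since $2\sin^2(\pi x)$ is a doubling weight and $Q_f(\tau,\tau) \to 7$.

To include perturbations we allow a more general dependence on the frequency.

\begin{definition}[Monotone Sequence]
Continuous maps $g_0,\ldots,g_{n-1} : \R \times [0,1] \to \R$ form a {\em monotone sequence}
if $g_j(\cdot,t) \in \cH$ and $g_j(x,t) - t/2$ is nondecreasing in $t$.
The sequence is {\em $\delta$-close} to a rough family $\cF$ if each $g_j$ is $2L$-Lipschitz in $x$
and $|g_j(x,t) - f_j(x) - t| \le \delta$ for some $f_j \in \cF$ and all $x,t$.
\end{definition}

Fix $x_0$, independent of $t$, and let $x_{j+1}(t) = g_j(x_j(t),t)$.
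For $s>t$ and $k \in \Z$ the definition gives
\begin{equation}
x_j(s) - x_j(t) \ge k \quad \Rightarrow \quad x_{j+1}(s) - x_{j+1}(t) \ge k + \tfrac12 (s-t) \;.
\label{eq:order}
\end{equation}
We call $t \in (0,1)$ {\em regular} if each $g_j$ is $C^1$ near $(x_j(t),t)$.
The regular values form an open set.
Suppose that $g_j = f_{\xi_j} + t$ for a piecewise-smooth family and that $x_0$ is not a switching point.
Then all but finitely many $t$ are regular, because $x_j(t)$ is strictly increasing for $j \ge 1$.

At a regular value we write
\[
a_j = \partial_x g_j(x_j(t),t) \;, \qquad
D_n = a_0 a_1 \cdots a_{n-1} \;, \qquad
V_j = \frac{d x_j}{d t} \;.
\]
Thus $D_n = \partial x_n / \partial x_0$.
We have $V_j \ge a_{j-1} V_{j-1} + \frac12$, so $V_j \ge \frac12$ and
$a_{j-1} V_{j-1} \le V_j \re^{-1/(2V_j)}$ for $j \ge 1$.
Multiplying over $j = 2,\ldots,n$, and assuming $a_0 \le 2L$, we obtain
\begin{equation}
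D_n \le 4 \re L \, V_n \exp \bigg( -\frac12 \sum_{j=1}^n \frac{1}{V_j} \bigg) \;.
\label{eq:DV}
\end{equation}
Contraction will therefore follow from a lower bound on the average of $1/V_j$.

\section{Crossings of orbits}
\label{sec:CROSS}

By (\ref{eq:order}), an orbit can overtake each integer translate of a slower orbit only once.
The following lemma converts this into an $L^2$ estimate.

\begin{lemma}
Consider a monotone sequence, an interval $I = [t_-,t_+] \subset [0,1]$
and a Borel set $A \subset I$ of regular values.
For $1 \le j \le n$ and $0 \le u \le \frac14$,
the image of Lebesgue measure on $A$ under $t \mapsto x_j(t) - ut$ has a density $\pi_{j,u}$ on $\T$, and
\begin{equation}
\sum_{j=1}^n \int_0^{1/4} \| \pi_{j,u} \|_{L^2(\T)}^2 \, du \le
\int_A \sum_{j=1}^n \frac{dt}{2 V_j(t)} + 2 |I| \big( x_n(t_+) - x_n(t_-) \big) \;.
\label{eq:cross}
\end{equation}
\label{le:cross}
\end{lemma}

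\begin{proof}
The function $X(t) = x_j(t) - ut$ is strictly increasing,
and near $A$ it is $C^1$ with derivative $V_j - u \ge V_j/2$.
So the density exists and
\[
\| \pi_{j,u} \|^2 = \int_A \pi_{j,u}(X(t)) \, dt
= \int_A \; \sum_{s \in A ,\; X(s) - X(t) \in \Z} \frac{1}{V_j(s) - u} \, dt \;.
\]
The terms with $s = t$ contribute at most the first term on the right of (\ref{eq:cross}).

Now fix $t$, $j$ and $k \in \Z$.
For $s \ne t$ the equation $X(s) - X(t) = k$ is equivalent to $u = U_{j,k}(s)$, where
\[
U_{j,k}(s) = \frac{x_j(s) - x_j(t) - k}{s-t} \;, \qquad
U_{j,k}'(s) = \frac{V_j(s) - U_{j,k}(s)}{s-t} \;.
\]
We change variables from $u$ to $s$ by the area formula.
The terms with $s \ne t$ then contribute exactly
\begin{equation}
\int_A \int_A \frac{\# \{ (j,k) ~|~ 0 \le U_{j,k}(s) \le \frac14 \}}{|s-t|} \, ds \, dt \;.
\label{eq:offdiag}
\end{equation}
The integrand is symmetric, so let $s>t$ and put $d_j = x_j(s) - x_j(t)$.
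The pair $(j,k)$ is counted when $k \le d_j \le k + \frac14 (s-t)$.
By (\ref{eq:order}) this can happen only at the first $j$ for which $d_j \ge k$,
and only if $1 \le k \le d_n$.
Thus the count is at most $d_n$, and (\ref{eq:offdiag}) is at most
\[
2 \int_0^{|I|} \frac{1}{h} \int_{t_-}^{t_+ - h} \big( x_n(t+h) - x_n(t) \big) \, dt \, dh
\le 2 |I| \big( x_n(t_+) - x_n(t_-) \big) \;. \qedhere
\]
\end{proof}

\section{Complex frequencies}
\label{sec:WELD}

Let $\Xi$ be a compact metric space and let $\xi \mapsto f_\xi \in \cH$ be continuous,
with every $f_\xi$ $L$-Lipschitz and $L$-quasisymmetric.
Let $\Omega = \Xi^\Z$, with left shift $\sigma$.
For $\omega \in \Omega$ we write $f_j = f_{\omega_j}$.
The forced system is the homeomorphism
\begin{equation}
F_t(\omega,x) = (\sigma \omega, f_0(x) + t)
\label{eq:skew}
\end{equation}
of $\Omega \times \T$.

We need four standard facts about quasiconformal maps \cite{Ah66,AhBe60,LeVi73}.
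\begin{enumerate}[label=(Q\arabic*)]
\item
If $f$ is $L$-quasisymmetric and $m_\pm = \int_0^1 f(x \pm sy) \, ds$, then the Beurling--Ahlfors extension
$x + \ri y \mapsto \frac12 (m_+ + m_-) + \ri (m_+ - m_-)$
is a quasiconformal homeomorphism of the upper half-plane, with dilatation bounded in terms of $L$.
\item
Each Beltrami coefficient of norm less than $1$ belongs to a unique quasiconformal homeomorphism of $\C$
that fixes $0$ and $1$.
For coefficients with norms bounded away from $1$,
convergence almost everywhere gives locally uniform convergence of the maps,
and holomorphic dependence on a parameter gives holomorphic dependence of their values.
\item
A sequence of uniformly quasiconformal embeddings into $\C$ that fix $0$ and $1$,
defined on domains that exhaust $\C$,
has a subsequence converging locally uniformly to a quasiconformal homeomorphism of $\C$.
\item
A homeomorphism of the sphere that is conformal off a quasicircle is conformal.
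\end{enumerate}

\begin{lemma}
Let $\omega \in \Omega$ and $z = t + \ri \eta$ with $\eta>0$.
There are a quasiconformal homeomorphism $\Phi = \Phi^{\omega,z}$ of $\C$
and continuous injections $\varphi_j = \varphi_j^{\omega,z}$, $j \in \Z$,
of the strip $S_\eta = \{ 0 \le \Im \zeta \le \eta \}$ into $\C$, holomorphic in its interior, such that
\begin{enumerate}[label=\roman*),ref=\roman*]
\item
$\Phi$ and each $\varphi_j$ commute with translation by $1$, $\Phi(0) = 0$, and $\Phi = \varphi_0$ on $\R$;
\item
$\varphi_j(S_\eta) = \Phi(B_j)$, where $B_j = \{ -j \le \Im \zeta \le 1-j \}$;
\item
\label{it:glue}
$\varphi_{j+1}(f_j(x) + z) = \varphi_j(x)$ for $x \in \R$;
\item
$\varphi_j^{\sigma \omega,z} - \varphi_{j+1}^{\omega,z}$ is constant;
\item
$\Phi^{\omega,z}(\zeta)$ is continuous in $(\omega,z,\zeta)$ and holomorphic in $z$.
\end{enumerate}
\label{le:weld}
\end{lemma}

\begin{proof}
For $f \in \cH$ the extension in (Q1) commutes with translation by $1$.
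On the line $y=1$ it is the translation by $\int_0^1 f - \frac12$.
Follow it by the horizontal shear that removes this translation, and conjugate by $y \mapsto 1-y$.
The result is a quasiconformal map $G_f$ of $B_0$ onto itself with
$G_f(x) = x$ and $G_f(x+\ri) = f(x) + \ri$.
Its dilatation is bounded uniformly over $\Xi$,
and its derivative at each interior point depends continuously on $f$.

Let $\Lambda_z(x + \ri y) = x + yz$ and define
\begin{equation}
\Psi_j : B_j \to S_\eta \;, \qquad \Psi_j(\zeta) = \Lambda_z \big( G_{f_{j-1}}(\zeta + \ri j) \big) \;.
\label{eq:Psi}
\end{equation}
The Beltrami coefficient of $\Lambda_z$ is $(\ri - z)/(\ri + z)$.
Hence that of $\Psi_j$ is holomorphic in $z$,
and its norm is bounded away from $1$ uniformly in $j$ and $\omega$ and locally uniformly in $z$.
Let $\Phi$ be the map given by (Q2) whose coefficient on each $B_j$ is that of $\Psi_j$,
and let $\varphi_j = \Phi \circ \Psi_j^{-1}$.

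The coefficient is periodic, so $\Phi$ conjugates translation by $1$ to a conformal automorphism of $\C$.
This automorphism has no fixed point and sends $0$ to $1$, so it is translation by $1$.
Both sides of (\ref{it:glue}) equal $\Phi(x - \ri j)$.
Uniqueness in (Q2) gives $\Phi^{\sigma \omega,z}(\zeta) = \Phi^{\omega,z}(\zeta - \ri) - \Phi^{\omega,z}(-\ri)$,
which implies (iv).
Part (v) follows from (Q2).
\end{proof}

\section{A three-point modulus}
\label{sec:MOD}

We wish to measure the bending of the curve $\Phi(\R)$ by a {\em bounded} harmonic function of $z$.
The angle between two chords is unbounded because the curve may spiral,
so we use periods of an elliptic integral.

Let $\Phi$ be an orientation-preserving homeomorphism of $\C$.
Let ${\bf s} = (s_1,s_2,s_3)$ be real with $s_1 < s_2 < s_3$,
and put $w_i = \Phi(s_i)$ and $R(w) = (w-w_1)(w-w_2)(w-w_3)$.
Let $\gamma_1$ be a smooth Jordan curve separating $\Phi([s_1,s_2])$ from $\Phi([s_3,\infty))$,
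and $\gamma_2$ one separating $\Phi([s_2,s_3])$ from $\Phi((-\infty,s_1])$.
Each is a core curve of an annulus and encloses two roots of $R$.
So the periods
\[
\Pi_i = \oint_{\gamma_i} \frac{dw}{\sqrt{R(w)}} \;, \qquad i = 1,2,
\]
are well defined up to sign.
Lifts of $\gamma_1$ and $\gamma_2$ form a homology basis of the torus $v^2 = R(w)$.
This is classical when $\Phi$ is the identity,
and it follows in general because $\Phi$ lifts to a homeomorphism between the two tori.
In particular $\Pi_2/\Pi_1$ is not real.

\begin{definition}
The {\em modulus} $m(\Phi;{\bf s})$ is the one of the numbers $\pm \ri \Pi_2/\Pi_1$ that has positive real part.
\end{definition}

The modulus depends only on the restriction of $\Phi$ to $\R$.
It is unchanged by complex affine changes of $w$ and by increasing affine changes of the real variable.
Under a small perturbation the same contours may be used.
Hence $m$ is continuous in ${\bf s}$ and under locally uniform convergence of homeomorphisms,
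and $m(\Phi^{\omega,z};{\bf s})$ is holomorphic in $z$.

\begin{lemma}
\begin{enumerate}[label=\roman*),ref=\roman*]
\item
\label{it:line}
If $m(\Phi;{\bf s})$ is real, then $w_2$ lies on the open segment from $w_1$ to $w_3$.
\item
\label{it:limit}
Suppose $\Phi_k \to h$ uniformly on $[s_1,s_3]$, where $h$ is real and nondecreasing and $h(s_2) < h(s_3)$.
If $h(s_1) < h(s_2)$, then $m(\Phi_k;{\bf s})$ tends to a positive real number.
If $h(s_1) = h(s_2)$, then $|m(\Phi_k;{\bf s})| \to \infty$.
\end{enumerate}
\label{le:mod}
\end{lemma}

\begin{proof}
The ratio $(w_2-w_1)/(w_3-w_1)$ is the value of the elliptic modular function at $\ri m$.
That function maps the positive imaginary axis onto $(0,1)$ \cite[Ch.~7]{Ah79}, which proves (\ref{it:line}).

For (\ref{it:limit}), take an open disk that contains $[h(s_1),h(s_2)]$ and whose closure omits $h(s_3)$.
For large $k$ its boundary is freely homotopic, in the complement of the roots,
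to a curve $\gamma_1$ drawn close to $\Phi_k([s_1,s_2])$.
So $\Pi_1$ may be computed on this fixed circle, and $\Pi_1^2$ has a finite limit.
If $h(s_1) < h(s_2)$ the same holds for $\Pi_2$.
The limits are then the periods for three distinct real roots, whose ratio is purely imaginary.
If $h(s_1) = h(s_2)$ we use the formula for the area of the torus,
\[
|\Pi_1|^2 \Re m = |\Im (\Pi_2 \overline{\Pi}_1)| = 2 \int_\C \frac{d^2 w}{|R(w)|} \;.
\]
The integral tends to infinity by Fatou's lemma, because the limit of $R$ has a double root.
\end{proof}

\section{Synchronization}
\label{sec:SYNC}

Let $\bP$ be a $\sigma$-invariant probability measure on $\Omega$.
An {\em $L^2$ density} for (\ref{eq:skew}) is a function $\rho \in L^2(\bP \times \Leb)$ such that
$\int_\T \rho(\omega,x) \, dx = 1$ almost surely and the measure $\rho \, d(\bP \times \Leb)$ is $F_t$-invariant.
The central step of the paper is the following rigidity statement.

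\begin{lemma}
In the setting of \S\ref{sec:WELD}, suppose that $F_t$ has an $L^2$ density
for every $t$ in a measurable set $E \subset \R$ with $|E|>0$.
Then $f_{\omega_0}$ is symmetric for $\bP$-almost every $\omega$.
\label{le:rigid}
\end{lemma}

Lemmas \ref{le:cross} and \ref{le:rigid} together yield our main theorem.

\begin{theorem}
Let $\cF$ be a rough family and let $\varepsilon>0$.
There exist $\lambda, \delta > 0$ and $n_0$, depending only on $\cF$ and $\varepsilon$, with the following property.
For every $n \ge n_0$, every monotone sequence $g_0,\ldots,g_{n-1}$ that is $\delta$-close to $\cF$, and every $x_0 \in \R$,
\begin{equation}
\frac1n \sum_{j=1}^n \frac{1}{V_j(t)} \ge 4 \lambda
\qquad {\rm and} \qquad
D_n(t) \le \re^{-\lambda n}
\label{eq:thm}
\end{equation}
for all regular $t \in [0,1]$ outside a set of measure less than $\varepsilon$.
\label{th:main}
\end{theorem}

The exceptional set depends on the sequence, on $n$ and on $x_0$.
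The choice $g_j = f_j + t$ is allowed for every $\varepsilon$, and it gives (\ref{eq:main}).
The $g_j$ themselves may be smooth.
For instance (\ref{eq:thm}) holds for the Arnold map (\ref{eq:arnold}) with $1-\delta \le K \le 1$ and any input.
By Herman's theorem \cite{He77}, $\delta$ must depend on $\varepsilon$ in this example,
and the conclusion fails for every family $\cF$ that contains a smooth diffeomorphism.

For ergodic forcing we can remove $\varepsilon$ and identify the attractors.
A {\em sink} of $F_t$ is an ergodic invariant probability measure $\nu$ with marginal $\bP$ such that
$\nu$ gives no mass to switching points, $\int \log f_0'(x) \, d\nu \in [-\infty,0)$,
and the fiber measures $\nu_\omega$ are uniform on finite sets $\Gamma(\omega)$ of constant cardinality.
The sets $\Gamma(\omega)$ form a finite-valued invariant graph.

\begin{theorem}
Let $\{ f_\xi \}$ be a piecewise-smooth rough family and let $\bP$ be ergodic.
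Then for almost every $t$, and $\bP$-almost every $\omega$, there is an open set $B(\omega) \subset \T$ of full measure
such that the orbit of each $x \in B(\omega)$ converges exponentially to an orbit in the graph of a sink.
Moreover, the Lipschitz constant of the $n$-fold composition on a neighborhood of $x$ decays exponentially in $n$.
\label{th:erg}
\end{theorem}

Suppose, for example, that $\xi$ is a continuous function of an angle that undergoes an ergodic translation of $\T^d$.
Distinct orbits of a translation never converge to one another.
So for almost every $t$ the forced map on $\T^{d+1}$ is not topologically conjugate to a translation.
This holds for (\ref{eq:saw}) and (\ref{eq:arnold}) at every forcing amplitude and every such frequency vector.
In the simplest case of constant forcing the sinks are attracting periodic orbits,
so the resonance tongues fill almost all of the $t$-axis.

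Lastly we consider maps of $\T \times \mathcal{Y}$, where $\mathcal{Y} \subset \R^{N-1}$ is open, of the form
\begin{equation}
x_{j+1} = f_{\xi_j}(x_j) + t + p_j(x_j,y_j) \;, \qquad y_{j+1} = q_j(x_j,y_j) \in \mathcal{Y} \;.
\label{eq:Ndim}
\end{equation}
We use the norm $|x| + |y|$.

\begin{theorem}
Let $\{ f_\xi \}$ be a piecewise-smooth rough family whose inverses are also $L$-Lipschitz, and let $\varepsilon>0$.
There exist $\lambda,\delta>0$ and $n_0$ such that the following holds for every $N$ and every sequence $(\xi_j)$.
Suppose that $|p_j| \le \delta$, and that $p_j$ and $q_j$ are $\delta$-Lipschitz
and are $C^1$ off the switching manifolds $x = c_i(\xi_j)$.
Then for every $n \ge n_0$ and every $(x_0,y_0)$ off the switching manifolds,
\[
\left\| \frac{\partial (x_n,y_n)}{\partial (x_0,y_0)} \right\| \le \re^{-\lambda n}
\]
for all $t \in [0,1]$ outside a set of measure less than $\varepsilon$.
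\label{th:N}
\end{theorem}

An example is the forced, dissipative, piecewise-linear standard map
\[
v_{j+1} = b v_j + k \, {\rm dist}(x_j,\Z) + \xi_j \;, \qquad x_{j+1} = x_j + t + v_{j+1} \;,
\]
with $0<k<1$, $|\xi_j| \le 1$ and small $b>0$.
The substitution $y = \sqrt{b} \, v$ puts it in the form (\ref{eq:Ndim}) on $|y|<1$, with $\delta = O(\sqrt{b})$.

Lemma \ref{le:rigid} and the three theorems are proved in Appendix \ref{sec:PROOFS}.

\section{Conclusions}
\label{sec:CONC}

A circle homeomorphism with a corner contracts orbits exponentially at most frequencies, whatever signal drives it.
For stationary ergodic signals it synchronizes at almost every frequency.
The positive-measure sets of quasiperiodic motion found in smooth oscillators therefore have no counterpart for these maps.
The proof uses only the failure of symmetry at small scales.
It does not require bounded variation of the derivative or any condition on the product of the jumps.

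The results have several limitations.
The rate $\lambda$ comes from a compactness argument, and we have no estimate of its dependence on $\varepsilon$.
Theorem \ref{th:erg} does not say whether an attracting graph is continuous or strange.
In Thm.~\ref{th:N} the required dissipation depends on $\varepsilon$.
We have therefore not proved an almost-everywhere statement for a fixed $N$-dimensional map,
such as the border-collision maps of \cite{SiMe10}.
The obstacle is that the corners of an invariant circle move with $t$,
which destroys the holomorphic dependence in Lemma \ref{le:weld}.

\appendix

\section{Proofs for Section \ref{sec:SYNC}}
\label{sec:PROOFS}

\begin{proof}[Proof of Lemma \ref{le:rigid}]
In Steps 1 and 2 we fix $t \in E$ and show that the curve $\varphi_0(\R)$ flattens as $\eta \to 0$.
In Step 3 we deduce a bound on its bending that holds at every scale.
In Step 4 we magnify the curve at points where $f_0$ is not symmetric.

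{\bf Step 1:} {\em Bound the derivatives $\varphi_j'$ in $L^2$.}\\
Let $\cR$ be the set of complex-valued $L^2$ densities for $F_t$.
It is a nonempty closed affine subspace of $L^2(\bP \times \Leb)$,
so it has a unique element $\rho_*$ of least norm.
Since $F_t$ is invertible, the measure with density $|\rho_*|$ is invariant.
Its fiber mass $c(\omega) \ge 1$ is then $\sigma$-invariant, and $|\rho_*|/c \in \cR$.
Uniqueness gives $\rho_* = |\rho_*|/c \ge 0$.

Let $z = t + \ri \eta$ and
\[
\rho_\eta(\omega,x,u) = (\varphi_0^{\omega,z})'(x + \ri u \eta) \;, \qquad 0<u<1 \;.
\]
We regard $\rho_*$ as a function of $(\omega,x,u)$ that is independent of $u$.
Consider the mean height of the curve $\varphi_j(\R)$,
\[
Y_j = \int_\T \Im \varphi_j(x) \, \rho_*(\sigma^j \omega,x) \, dx \;.
\]
By Lemma \ref{le:weld}(\ref{it:glue}) and invariance,
$Y_{j-1} = \int_\T \Im \varphi_j(x + \ri \eta) \, \rho_*(\sigma^j \omega,x) \, dx$.
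The image of the $j^{\rm th}$ strip in $\C/\Z$ has finite area,
so $\rho_\eta(\sigma^j \omega,\cdot,\cdot)$ is square-integrable.
Integration along vertical segments gives
\begin{equation}
Y_{j-1} - Y_j = \eta \iint \Re \rho_\eta(\sigma^j \omega,x,u) \, \rho_*(\sigma^j \omega,x) \, dx \, du \;.
\label{eq:height}
\end{equation}
By Lemma \ref{le:weld}(iv,v) and the compactness of $\Omega$,
the oscillation of $\Im \varphi_j$ on $\R$ is at most a constant $C(z)$.
The images of the open strips $j = 1,\ldots,n$ are disjoint,
and they lie below $\varphi_0(\R)$ and above $\varphi_n(\R)$.
Comparing areas in $\C/\Z$,
\[
\eta \sum_{j=1}^n \iint |\rho_\eta(\sigma^j \omega,x,u)|^2 \, dx \, du \le Y_0 - Y_n + 2 C(z) \;.
\]
Substitute (\ref{eq:height}), take expectations, divide by $n \eta$ and let $n \to \infty$.
This gives $\| \rho_\eta \|^2 \le \Re \langle \rho_\eta, \rho_* \rangle$, and hence
\begin{equation}
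\| \rho_\eta \| \le \| \rho_* \| \;.
\label{eq:energy}
\end{equation}

{\bf Step 2:} {\em Pass to the limit $\eta \to 0$.}\\
Let $H_j(x) = \int_0^1 \varphi_j(x + \ri u \eta) \, du$.
This function is absolutely continuous with derivative $\bar{\rho}_\eta(\sigma^j \omega,\cdot)$,
where $\bar{\rho}_\eta = \int_0^1 \rho_\eta \, du$.
We first show that
\[
\Delta_\eta(\omega) = \sup_{x \in \R} |\varphi_0(x) - H_0(x)| + \sup_{x \in \R} |\varphi_0(x) - H_1(f_0(x)+t)|
\]
tends to zero in $L^2(\bP)$.

Let $J(\omega)$ be the sum of the $L^2(dx \, du)$ norms of
$\rho_\eta(\omega,\cdot,\cdot)$ and $\rho_\eta(\sigma \omega,\cdot,\cdot)$.
Let $\ell(x)$ be the total length of the arcs
$\varphi_0(x + \ri [0,\eta])$ and $\varphi_1(f_0(x) + t + \ri [0,\eta])$.
Since $f_0$ is $L$-Lipschitz, $\int_\T \ell \, df_0 \le L \eta J$.
Fix $0<\tau<\frac12$ and let $\kappa>0$ be the minimum of $f_\xi(x+\tau) - f_\xi(x)$ over $\xi$ and $x$.
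For any $x$ there are then points $x_- \in (x-\tau,x)$ and $x_+ \in (x,x+\tau)$ with $\ell(x_\pm) \le L \eta J/\kappa$.

For $u_0,u_1 \in (0,1)$ the sets
\[
\varphi_0 \big( [x_-,x_+] + \ri [0,u_0 \eta] \big) \quad {\rm and} \quad
\varphi_1 \big( [f_0(x_-),f_0(x_+)] + t + \ri [u_1 \eta,\eta] \big)
\]
share one side and together form a closed Jordan domain.
This domain contains $\varphi_0(x)$, $\varphi_0(x + \ri u_0 \eta)$ and $\varphi_1(f_0(x) + t + \ri u_1 \eta)$.
Its diameter is at most the length of its boundary.
By the Cauchy--Schwarz inequality, the two horizontal sides have total length
at most $\sqrt{2 L \tau} \, J$ on average over $u_0$ and $u_1$.
Therefore
\[
\Delta_\eta \le 2 J \big( 2 L \eta/\kappa + \sqrt{2 L \tau} \big) \;.
\]
By (\ref{eq:energy}), $J$ is bounded in $L^2(\bP)$.
Letting $\eta \to 0$ and then $\tau \to 0$ proves the claim.

Now let $\psi$ and $\partial_x \psi$ be continuous on $\Omega \times \T$. Then
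\[
\int (\psi - \psi \circ F_t) \, \bar{\rho}_\eta \, d(\bP \times \Leb)
= \int_\Omega \int_\T \psi(\sigma \omega, f_0(x)+t) \, d \big[ H_1(f_0(x)+t) - H_0(x) \big] \, d\bP \;.
\]
Integration by parts bounds this by $\sup |\partial_x \psi| \int \Delta_\eta \, d\bP$, which tends to zero.
Also $\int_\T \bar{\rho}_\eta \, dx = 1$.
So every weak limit of $\bar{\rho}_\eta$ as $\eta \to 0$ lies in $\cR$.
By (\ref{eq:energy}) it has norm at most $\| \rho_* \|$, and so it equals $\rho_*$.
The same bound shows that the convergence is strong.

Along a subsequence we therefore have $\Delta_\eta(\omega) \to 0$ and
$\bar{\rho}_\eta(\omega,\cdot) \to \rho_*(\omega,\cdot)$ in $L^2(\T)$, for almost every $\omega$.
Since $\varphi_0(0) = 0$, along this subsequence
\begin{equation}
\Phi^{\omega,t + \ri \eta}(x) \to \int_0^x \rho_*(\omega,y) \, dy \qquad {\rm uniformly~on~} \R \;.
\label{eq:flat}
\end{equation}

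{\bf Step 3:} {\em Bound the bending at all scales.}\\
Let $\mathcal{K}_M$ be the set of absolutely continuous, nondecreasing functions $h$ with
$h(0) = 0$, $h(x+1) = h(x)+1$ and $\| h' \|_{L^2(\T)} \le M$.
It is compact in the uniform metric.
The condition
\begin{equation}
\liminf_{\eta \to 0} \, {\rm dist} \big( \Phi^{\omega,t + \ri \eta}|_\R, \mathcal{K}_M \big) = 0
\quad {\rm for~some~} M \in \mathbb{N}
\label{eq:borel}
\end{equation}
defines a Borel set of pairs $(\omega,t)$.
By (\ref{eq:flat}) and Fubini's theorem, for almost every $\omega$ it holds for almost every $t \in E$.
We fix such an $\omega$ for the rest of the proof.

For each ${\bf s}$ the function $z \mapsto m(\Phi^{\omega,z};{\bf s})$ is holomorphic with positive real part.
It therefore has a finite vertical limit at almost every real point.
Let $t \in E$ satisfy (\ref{eq:borel}) and be such a point for every rational ${\bf s}$.
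Let $h \in \mathcal{K}_M$ be the limit of $\Phi^{\omega,t + \ri \eta}|_\R$ along some sequence $\eta \to 0$.
If $h$ were constant on a rational interval $[s_1,s_2]$,
then Lemma \ref{le:mod}(\ref{it:limit}) with $s_3 = s_2+1$ would contradict the finiteness of the vertical limit.
So $h$ is strictly increasing,
and by the same lemma the vertical limit is a positive real number for every rational ${\bf s}$.

Thus $\arg m$ is a harmonic function of $z$, bounded by $\pi/2$,
whose boundary values vanish almost everywhere on $E$.
Its Poisson representation gives
\begin{equation}
\big| \arg m(\Phi^{\omega,z};{\bf s}) \big| \le \beta(z) \equiv
\frac12 \int_{\R \setminus E} \frac{\Im z}{|t - z|^2} \, dt \;.
\label{eq:bend}
\end{equation}
By continuity (\ref{eq:bend}) holds for every real triple ${\bf s}$.
Approaching a density point of $E$ vertically shows that $\inf_z \beta(z) = 0$.

{\bf Step 4:} {\em Magnify the curve.}\\
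Suppose that $f_0$ is not symmetric.
Then there are $b_k \in \R$ and $\tau_k \to 0$ such that $Q_{f_0}(b_k,\tau_k)$ tends to a limit other than $1$.
Let $\tau_k' = f_0(b_k + \tau_k) - f_0(b_k)$.
The maps
\[
x \mapsto \frac{f_0(b_k + \tau_k x) - f_0(b_k)}{\tau_k'}
\]
are $L$-quasisymmetric and fix $0$ and $1$.
Such maps form a compact family \cite{Ah66},
so we may assume that they converge to a homeomorphism $\hat{f}$ of $\R$.
By construction $\hat{f}(-1) \ne -1$.

Fix $z$, write $\Phi = \Phi^{\omega,z}$, and rescale $\Phi$ and the charts (\ref{eq:Psi}):
\begin{gather*}
\Phi_k(\zeta) = \frac{\Phi(b_k + \tau_k \zeta) - \Phi(b_k)}{\Phi(b_k + \tau_k) - \Phi(b_k)} \;, \\
\Psi_k^+(\zeta) = \frac{\Psi_0(b_k + \tau_k \zeta) - b_k}{\tau_k} \;, \qquad
\Psi_k^-(\zeta) = \frac{\Psi_1(b_k + \tau_k \zeta) - f_0(b_k) - z}{\tau_k'} \;.
\end{gather*}
These maps fix $0$ and $1$, and their dilatations are bounded independently of $k$.
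The map $\Psi_k^\pm$ is defined for $0 \le \pm \Im \zeta \le 1/\tau_k$ and preserves $\R$,
so it extends by reflection.
By (Q3), along a subsequence the three maps converge to quasiconformal homeomorphisms
$\hat{\Phi}$ and $\hat{\Psi}^\pm$ of $\C$.
On $\R$ we have $\hat{\Psi}^+ = {\rm id}$ and $\hat{\Psi}^- = \hat{f}$.

The maps $\alpha_\pm = \hat{\Phi} \circ (\hat{\Psi}^\pm)^{-1}$ are limits of rescalings of $\varphi_0$ and $\varphi_1$.
They therefore map the upper and lower half-planes conformally onto the two sides of the quasicircle $\hat{\Phi}(\R)$.
They fix $0$, $1$ and $\infty$, and
\begin{equation}
\alpha_+(x) = \hat{\Phi}(x) = \alpha_-(\hat{f}(x)) \;, \qquad x \in \R \;.
\label{eq:weld}
\end{equation}
Suppose that $\tilde{\alpha}_\pm$ is the pair obtained from another value of $z$.
By (\ref{eq:weld}) the maps $\tilde{\alpha}_\pm \circ \alpha_\pm^{-1}$ join to form a homeomorphism of the sphere.
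It is conformal by (Q4), so it is the identity.
Hence $\hat{\Phi}|_\R$ does not depend on $z$.

The bound (\ref{eq:bend}) holds for all triples, so it passes to $\Phi_k$ and then to $\hat{\Phi}$.
Thus $|\arg m(\hat{\Phi};{\bf s})| \le \beta(z)$ for every $z$, and $m(\hat{\Phi};{\bf s})$ is real for every ${\bf s}$.
By Lemma \ref{le:mod}(\ref{it:line}), $\hat{\Phi}$ maps $\R$ increasingly onto $\R$.
Then $\alpha_\pm$ are automorphisms of the half-planes that fix $0$, $1$ and $\infty$, so both are the identity.
Now (\ref{eq:weld}) gives $\hat{f} = {\rm id}$, which contradicts $\hat{f}(-1) \ne -1$.
\end{proof}

\begin{proof}[Proof of Thm.~\ref{th:main}]
We take $\delta \le 1$, so that $|x_n(t) - x_0| \le Cn$ with $C$ depending only on $\cF$.
Since $x_n$ is increasing, $V_n \le 4Cn/\varepsilon$ outside a set of measure at most $\varepsilon/2$.
In view of (\ref{eq:DV}), it is enough to prove the first inequality in (\ref{eq:thm}) for every $\varepsilon$.

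Suppose that this fails for some $\varepsilon$.
Then for each $k \in \mathbb{N}$ there are a monotone sequence of length $n_k \ge k$ that is $(1/k)$-close to $\cF$,
an orbit $x_j^k(t)$, and an open set $A_k$ of regular values, such that
\begin{equation}
|A_k| \ge \varepsilon \qquad {\rm and} \qquad
\frac{1}{n_k} \sum_{j=1}^{n_k} \frac{1}{V_j^k(t)} < \frac1k \quad {\rm on~} A_k \;.
\label{eq:bad}
\end{equation}

{\bf Step 1:} {\em Construct a stationary limit.}\\
Take $\Xi = \cF$.
Let $\omega^k \in \Omega$ be the periodic extension of the maps $f_0,\ldots,f_{n_k-1} \in \cF$
that approximate the $k^{\rm th}$ sequence.
Let $\bP_k$ be the invariant probability measure on the orbit of $\omega^k$,
and let $r_k(t) = (x_{n_k}^k(t) - x_0^k)/n_k$.
Define a measure $\mu_k$ on $[0,1] \times \Omega \times \T$ by
\[
\int \psi \, d\mu_k = \frac{1}{n_k} \sum_{j=1}^{n_k} \int_{A_k} \psi \big( t,\sigma^j \omega^k,x_j^k(t) \big) \, dt \;.
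\]
We pass to a subsequence along which $\bP_k \to \bP$ and $\mu_k \to \mu$ weakly,
the indicator functions of $A_k$ converge weakly in $L^2$ to a function $\chi \ge 0$,
and $r_k \to r$ pointwise (Helly's theorem).
Then $\bP$ is $\sigma$-invariant, $\int \chi \ge \varepsilon$, and $r$ is bounded and nondecreasing.

The marginal of $\mu_k$ on $[0,1] \times \Omega$ is $\Leb|_{A_k} \times \bP_k$,
so that of $\mu$ is $\chi \, dt \times \bP$.
Since $|x_{j+1}^k - f_j(x_j^k) - t| \le 1/k$, a telescoping sum shows that
$\mu$ is invariant under $(t,\omega,x) \mapsto (t,F_t(\omega,x))$.
Disintegrating in $t$, we may write $\mu = \int \chi(t) \, (\delta_t \times \nu_t) \, dt$.
For almost every $t$ with $\chi(t)>0$, the probability measure $\nu_t$ is $F_t$-invariant and has marginal $\bP$.

{\bf Step 2:} {\em Show that the measures $\nu_t$ have $L^2$ densities.}\\
Let $\psi$ be continuous on $\Omega \times \T$ and let $I = [t_-,t_+] \subset [0,1]$ have midpoint $t_0$. Put
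\[
Z_k = \frac{4}{n_k} \sum_{j=1}^{n_k} \int_0^{1/4} \int_{A_k \cap I}
\psi \big( \sigma^j \omega^k, x_j^k(t) - u(t-t_0) \big) \, dt \, du \;.
\]
The inner integral equals $\int_\T \psi(\sigma^j \omega^k, x + u t_0) \, \pi_{j,u}(x) \, dx$,
where $\pi_{j,u}$ is the density of Lemma \ref{le:cross} for $A = A_k \cap I$.
The Cauchy--Schwarz inequality, (\ref{eq:cross}) and (\ref{eq:bad}) give
\[
|Z_k|^2 \le \| \psi \|^2_{L^2(\bP_k \times \Leb)} \Big( \frac2k + 8 |I| \big( r_k(t_+) - r_k(t_-) \big) \Big) \;.
\]
Letting $k \to \infty$ and dividing by $|I|^2$,
\[
\bigg| \frac{4}{|I|} \int_I \chi(t) \int_0^{1/4} \!\! \int \psi \big( \omega, x - u(t-t_0) \big) \, d\nu_t \, du \, dt \bigg|^2
\le 8 \, \frac{r(t_+) - r(t_-)}{|I|} \, \| \psi \|^2_{L^2(\bP \times \Leb)} \;.
\]
Almost every $t_0$ is a point of differentiability of $r$,
and a Lebesgue point of $t \mapsto \chi(t) \int \psi \, d\nu_t$ for all $\psi$ in a countable dense set.
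Shrinking $I$ to such a point yields
\[
\chi(t_0) \Big| \int \psi \, d\nu_{t_0} \Big| \le \sqrt{8 r'(t_0)} \, \| \psi \|_{L^2(\bP \times \Leb)}
\]
for all continuous $\psi$.
By the Riesz representation theorem, $F_t$ has an $L^2$ density for almost every $t$ with $\chi(t)>0$.
These $t$ form a set of measure at least $\varepsilon$.
By Lemma \ref{le:rigid}, $\cF$ contains a symmetric map, which is a contradiction.
\end{proof}

\begin{proof}[Proof of Thm.~\ref{th:erg}]
By periodicity we may assume that $t \in [0,1]$.
Let $\Sigma \subset \Omega \times \T$ be the closed set on which $x = c_i(\omega_0)$ for some $i$,
and write $a(\omega,x) = f_0'(x)$ off $\Sigma$.

{\bf Step 1:} {\em Discard a null set of frequencies.}\\
For fixed $\omega$ and $x_0$, each $x_j(t)$ with $j \ge 1$ is strictly increasing.
So the orbit meets $\Sigma$ at a positive time for only countably many $t$.
Apply this with $x_0 = c_i(\omega_0)$.
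By Fubini's theorem and Poincar\'e recurrence, for almost every $t$,
\begin{enumerate}[label=(\alph*)]
\item every $F_t$-invariant measure with marginal $\bP$ gives $\Sigma$ measure zero.
\end{enumerate}
Next fix $(\omega,x_0) \notin \Sigma$.
By Thm.~\ref{th:main} and Fatou's lemma,
the set of $t$ for which $\frac1n \sum_{j \le n} 1/V_j \to 0$ has measure at most $\varepsilon$, for every $\varepsilon$.
So for almost every $t$,
\begin{enumerate}[label=(\alph*),start=2]
\item the orbit of almost every $(\omega,x)$ avoids $\Sigma$ and satisfies $\limsup_n \frac1n \sum_{j=1}^n 1/V_j > 0$.
\end{enumerate}
We fix $t$ satisfying (a) and (b).

{\bf Step 2:} {\em Construct the basins.}\\
This step is standard.
Let $\nu$ be ergodic with marginal $\bP$ and $\int \log a \, d\nu < 0$.
Let $a^\tau(\omega,x) \le L$ be the Lipschitz constant of $f_0$ on $[x-\tau,x+\tau]$.
Off $\Sigma$ it decreases to $a$ as $\tau \to 0$.
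So $\int \log a^\tau \, d\nu < -\kappa$ for some $\tau,\kappa>0$.
For $\nu$-almost every $(\omega,x)$ there is then $C \ge 1$ with
$\prod_{j<n} a^\tau \circ F_t^j \le C \re^{-\kappa n}$ for all $n$.
By induction, the $n$-fold composition has Lipschitz constant at most $C \re^{-\kappa n}$
on the interval of radius $\tau/C$ about $x$.

Almost surely this interval has positive $\nu_\omega$-measure.
Its images keep that measure while their lengths tend to zero.
By Birkhoff's theorem this is impossible if the fiber measures have no atoms.
The invariant function $\nu_\omega(\{x\})$ is therefore a positive constant, and $\nu$ is a sink.

Consider the set of $(\omega,x)$ such that $x$ lies in an open interval with rational endpoints
that meets $\Gamma(\omega)$ and on which the Lipschitz constants decay exponentially.
The {\em basin} of $\nu$ is the union of this set and its preimages under the iterates of $F_t$.
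It has full $\nu$-measure and positive $(\bP \times \Leb)$-measure.
For almost every $\omega$ all of its points are generic for $\nu$.
So distinct basins are disjoint modulo null sets, and there are only countably many sinks.
Let $B$ be the union of their basins.
The fibers $B(\omega)$ are open and their points have the properties stated in the theorem.

{\bf Step 3:} {\em Show that $B$ has full measure.}\\
The complement $B^c$ is forward invariant.
The set $B$ is a countable union of sets $F_t^{-n}(\Omega' \times U)$ with $\Omega'$ measurable and $U$ open.
By Lusin's theorem there are compact sets $\Omega_i$ with $\bP(\Omega_i) \to 1$
such that $B^c \cap (\Omega_i \times \T)$ is closed.

Suppose that $B^c$ has positive measure.
Choose $(\omega,x) \in B^c$ satisfying (b),
with $\omega$ generic for $\bP$ and visiting each $\Omega_i$ with frequency $\bP(\Omega_i)$.
Take times $n$ along which $\frac1n \sum_{j \le n} 1/V_j$ tends to some $c>0$
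and the empirical measures of the orbit converge to some $\nu$.
Then $\nu$ is invariant with marginal $\bP$, and $\nu(B^c) \ge \bP(\Omega_i)$ for each $i$, so $\nu(B^c) = 1$.

Let
\[
T_k = \sum_{i=0}^{k-1} \prod_{l=1}^{i} a \circ F_t^{-l} \;.
\]
For $j \ge k$ we have $V_j \ge T_k(F_t^j(\omega,x))$.
The function $1/T_k$ is bounded by $1$, and by (a) it is continuous $\nu$-almost everywhere.
Hence $\int (1/T_k) \, d\nu \ge c$ for every $k$,
and $\lim_k T_k$ is finite on a set of positive $\nu$-measure.

The same is true for some ergodic component $\nu'$ of $\nu$ that has marginal $\bP$ and satisfies $\nu'(B^c) = 1$.
On that set the Birkhoff sums of $\log a$ under $F_t^{-1}$ tend to $-\infty$.
Since $\log a$ is bounded above, Birkhoff's theorem rules out $\int \log a \, d\nu' > 0$.
The integral cannot be zero either, because the Birkhoff sums of an integrable function of mean zero
return infinitely often to each neighborhood of zero, almost surely \cite{At76}.
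By Step 2, $\nu'$ is a sink and $\nu'(B) = 1$, which is a contradiction.
\end{proof}

\begin{proof}[Proof of Thm.~\ref{th:N}]
Take $\delta \le 1/(9L)$, no larger than the value in Thm.~\ref{th:main}.
We claim that the $j^{\rm th}$ image of the circle $y = y_0$ is a graph $y = W_j(x,t)$,
where $W_j$ is $1$-Lipschitz in each variable.
This is clear for $j=0$. Suppose that it holds for $j$, and let
\[
g_j(x,t) = f_{\xi_j}(x) + t + p_j(x,W_j(x,t)) \;.
\]
The difference quotients of $g_j$ lie in $[1/(2L),2L]$ in $x$ and in $[1-\delta,1+\delta]$ in $t$.
So the inverse of $g_j(\cdot,t)$ is $2L$-Lipschitz in $x$ and $4L$-Lipschitz in $t$.
The next graph is given by
\begin{equation}
W_{j+1}(g_j(x,t),t) = q_j(x,W_j(x,t)) \;.
\label{eq:graph}
\end{equation}
Its Lipschitz constants are at most $4L\delta$ in $x$ and $9L\delta$ in $t$, which proves the claim.

The $g_j$ form a monotone sequence that is $\delta$-close to the family $\{ f_\xi \}$,
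and its orbit is the first component of the orbit of (\ref{eq:Ndim}).
For all but finitely many $t$ the points $x_0,\ldots,x_{n-1}$ avoid the switching points.
Such $t \in (0,1)$ are regular, by (\ref{eq:graph}), the inverse function theorem and induction.
So Thm.~\ref{th:main} applies.

It remains to bound the full Jacobian by $D_n$.
Let $(dx_j,dy_j)$ be a tangent orbit and let $e_j = dy_j - \partial_x W_j \, dx_j$, so that $e_0 = dy_0$.
Differentiating (\ref{eq:Ndim}) and (\ref{eq:graph}) gives
\[
dx_{j+1} = a_j \, dx_j + \partial_y p_j \, e_j \;, \qquad
e_{j+1} = \big( \partial_y q_j - \partial_x W_{j+1} \, \partial_y p_j \big) e_j \;.
\]
Since $2\delta \le a_j/2$, we have $|e_j| \le 2^{-j} D_j |e_0|$.
Summing the first equation then gives $|dx_n| \le D_n (|dx_0| + |e_0|)$.
Hence the Jacobian has norm at most $3 D_n$.
The theorem follows after halving $\lambda$ and increasing $n_0$.
\end{proof}

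\end{document}
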